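\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\allowdisplaybreaks \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\de}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\pe}{\preccurlyeq}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sign}{sign}

\title[Non-uniqueness of forced ideal flows near a corner]{Non-uniqueness of forced ideal flows in domains with an obtuse or reentrant corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
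We prove that Yudovich's uniqueness theorem for the planar Euler equations with an external force fails in every bounded simply connected domain having a straight corner wider than a right angle. The two solutions start from rest and have H\"older continuous vorticity, and the force is of class $C^{1,\gamma}$ in space. As a consequence, the theorem holds in a polygon if and only if the polygon is a rectangle or a triangle with no obtuse angle.
\end{abstract}

\maketitle

{\small
\noindent\textbf{Keywords:} Euler equations, corner singularities, Yudovich solutions, non-uniqueness

\medskip
\noindent\textbf{MSC 2020:} 35Q31, 76B03, 35A02, 35J25}

\section{Introduction}

This paper concerns the uniqueness of planar ideal flows with bounded vorticity when the container has a corner.

Let $\Omega\subset\R^2$ be bounded, open, and simply connected. The velocity $u$ of a fluid which is initially at rest and is driven by a force $f$ solves
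\begin{equation}\label{euler}
\begin{cases}
\partial_tu+\dive(u\otimes u)+\nabla p=f,\quad \dive u=0&\text{in }(0,1)\times\Omega,\\
u\text{ tangent to }\partial\Omega,\quad u(0)=0.
\end{cases}
\end{equation}
When $\partial\Omega$ is smooth and $\curl f$ is bounded, Yudovich's theorem \cite{Y} provides exactly one solution with bounded vorticity.

The existence theory extends to very rough domains \cite{GL}. Uniqueness has been extended to rectangles in \cite{BDT}, and to piecewise smooth domains whose angles do not exceed $\pi/2$ in \cite{LMW,DT}. Past this angle the velocity need not be log-Lipschitz, and the available results deal with $f=0$ and special initial data. In \cite{L,LZ,HZ1,HZ2,AN2} the vorticity is constant near the boundary, or near its singular part. In \cite{AN1} it is non-negative and supported on one side of the bisector of the corner. These works leave open whether Yudovich's theorem survives an obtuse or reentrant corner. In the opposite direction, Vishik \cite{V} proved non-uniqueness for the forced equations in the whole plane, with unbounded vorticity in $L^p$, $p<\infty$. We know of no earlier example with bounded vorticity.

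We show that the theorem does not survive. Suppose that, near one of its points, $\partial\Omega$ consists of two segments enclosing an angle $\alpha\in(\pi/2,2\pi]\setminus\{\pi\}$; the value $2\pi$ corresponds to the tip of a slit. Choose an integer $N$ and an exponent $\gamma$ such that
\begin{equation}\label{exponents}
\nu:=\frac{N\pi}{\alpha}\in(1,2),\qquad 0<\gamma<\frac{2\nu-2}{3\nu-2}.
\end{equation}
We construct a force $f$, bounded in $C^{1,\gamma}$, and two different solutions of \eqref{euler} whose vorticities belong to $C^\gamma([0,1]\times\overline\Omega)$; see Theorem \ref{main}. Together with \cite{DT}, this determines all the polygons in which Yudovich's theorem holds (Corollary \ref{polygons}). The force is essential to our proof, and the case $f=0$ remains open.

Our splitting into regular and singular parts is suggested by the study of a moving crack by Caponi, Lucardesi, and Tasso \cite{CLT}. They split the displacement into a regular part and a multiple $k(t)$ of an explicit singular function, and they freeze the motion by a time-dependent change of variables. The singular part alone then accounts for the anomalous term in the energy balance, and examples are obtained by prescribing it and reading off the load. We split the stream function in a similar way. Our two solutions have stream functions
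\[
\psi^\pm(t)=k(t)S+\psi^R(t)\pm\varphi(t),
\]
where $S=r^\nu\sin\nu\theta$ near the vertex, $\psi^R(t)$ is smooth and compactly supported in $\Omega$, and $\varphi$ is a very small perturbation. The coefficient $k$ is smooth and changes sign infinitely often as $t\to0$. In coordinates adapted to $S$ the motion is a translation, and the effect of the corner can be computed explicitly: the fluid which passes it along the streamline $S=\ell$ is sheared by a factor $\ell^{-a}$, where $a=2-2/\nu\in(0,1)$.

This shear is used as an amplifier. A perturbation of wavelength $\ell$ acts on a ripple of vorticity of wavelength $\ell^{1+a}$ and amplitude $\ell^{a-\eps}$. The outcome is larger in $L^1$ by a factor $\ell^{-\eps}$, but it oscillates too fast to induce a significant velocity. One passage by the corner undoes the oscillation, and the new perturbation can act on a ripple placed on slightly higher streamlines. Infinitely many such stages, accumulating at $t=0$, give a nonzero solution of the linearized equation with zero initial datum.

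Three further ideas are borrowed. The passage from the linearized equation to two solutions with the same force goes back to Golovkin \cite{Go}. Each stage is a form of the echo mechanism for shear flows; see \cite{DM}. Infinite sequences of oscillating layers, sustained by a H\"older force, appear in the blow-up construction of \cite{CM}.

\medskip

The paper is organized as follows. Section \ref{sec-prel} contains the assumptions, the changes of variables, and the estimates on the Green function. In Section \ref{sec-amp} we analyze a single stage. In Section \ref{sec-main} we chain the stages and prove non-uniqueness.

\section{Preliminaries}\label{sec-prel}

\subsection{Notation}
We write $\nabla^\perp=(\partial_2,-\partial_1)$, so that $\curl\nabla^\perp=-\Delta$, and $\|h\|_1:=\int_\Omega|h|\,\de x$. The symbol $G$ denotes both the inverse of $-\Delta\colon H^1_0(\Omega)\to H^{-1}(\Omega)$ and its kernel. The kernel is symmetric and non-negative, and $\int_\Omega G(x,x')\,\de x$ is bounded in $x'$.

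\begin{definition}\label{def-sol}
Let $F\in L^\infty((0,1)\times\Omega)$. A function $\omega\in L^\infty((0,1)\times\Omega)$ is a \emph{solution with source $F$} if, setting $u:=\nabla^\perp G\omega$,
\[
\int_0^1\!\!\int_\Omega(\omega\,\partial_tg+\omega\,u\cdot\nabla g+Fg)\,\de x\,\de t=0\qquad\forall g\in C_c^\infty([0,1)\times\Omega).
\]
\end{definition}

Since $\Omega$ is simply connected, this is the usual weak form of \eqref{euler} with $F=\curl f$. The tangency condition is expressed by $G\omega\in H^1_0(\Omega)$.

\subsection{Standing assumptions}
After a rigid motion and a dilation, we assume that in polar coordinates
\[
\Omega\cap\{r<5\}=\{0<r<5,\ 0<\theta<\alpha\},\qquad \alpha\in(\pi/2,2\pi]\setminus\{\pi\}.
\]
Nothing is required of the rest of $\partial\Omega$. We fix $\nu$ and $\gamma$ as in \eqref{exponents}; one can take $N=1$ if $\alpha<\pi$, $N=2$ if $\pi<\alpha<2\pi$, and $N=3$ if $\alpha=2\pi$. With $a:=2-2/\nu\in(0,1)$, the condition on $\gamma$ reads $\gamma(1+a)<a$. We fix $\eps\in(0,a/2)$ such that
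\begin{equation}\label{eps}
\gamma(1+a)<a-\eps.
\end{equation}

Let $\chi_0(r)$ be a smooth cut-off function, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. We set
\[
S:=\chi_0(r)\,r^\nu\sin\nu\theta,\qquad X:=\nabla^\perp S,\qquad \omega_S:=-\Delta S.
\]
Then $S\in H^1_0(\Omega)$ and $S=G\omega_S$. The function $\omega_S$ is smooth in $(r,\theta)$, is supported in $\{2\le r\le3\}$, and vanishes on the two sides of the corner.

The construction depends on two small parameters $\delta$ and $\ell_0$. For $n\ge0$ we define
\begin{equation}\label{scales}
\ell_{n+1}:=\ell_n^{1+\delta},\qquad R_n:=\ell_n^\delta,\qquad M_n:=\ell_n^{\eps/\delta},
\end{equation}
so that $\ell_{n+1}=R_n\ell_n$ and $M_{n+1}=\ell_n^\eps M_n$.

The constants $c,C>0$ depend only on $\alpha$, $\nu$, and the order of the derivatives involved; only finitely many orders will occur. The constants $C'$ may also depend on $\Omega$, $\eps$, and $\delta$, but never on $n$ or $\ell_0$. When $n$ is fixed we write $\ell=\ell_n$ and
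\[
P\pe Q\quad\text{if}\quad P\le C'\ell^{-C\delta}Q,\qquad\qquad P\asymp Q\quad\text{if}\quad P\pe Q\pe P.
\]
For example, $R_n\asymp R_{n-1}\asymp1$, $\ell_{n-1}\asymp\ell_n$, $|\log\ell_n|\pe1$, and $2^n\pe1$. We choose first $\delta$ and then $\ell_0$ sufficiently small. In particular, a quantity which is $\pe\ell^\eps$ is at most $\ell^{\eps/2}$, and is negligible with respect to $R_n$ and $R_{n-1}$.

\subsection{The changes of variables}
We use two systems of coordinates in the sector $\Sigma:=\{0<r<1,\ 0<\theta<\pi/\nu\}\subset\Omega$.

\medskip
\noindent{\it Step 1.} The conformal map $\zeta=\xi+\ii\eta:=(x_1+\ii x_2)^\nu$ sends $\Sigma$ onto the upper half of the unit disc, and $S=\eta$ there. We identify functions of $x$ with functions of $\zeta$. Setting $\rho(\zeta):=\nu^{-2}|\zeta|^{-a}$, we have
\[
\de x=\rho\,\de\zeta,\qquad \Delta_x=\rho^{-1}\Delta_\zeta,\qquad
\nabla_x^\perp g\cdot\nabla_xh=\rho^{-1}[g,h],
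\]
where $[g,h]:=\partial_\eta g\,\partial_\xi h-\partial_\xi g\,\partial_\eta h$. We introduce the points $\xi_n:=(-1)^nR_n$, which alternate between the two sides of the vertex, and the sets
\[
T_n:=\{|\zeta|<1/4,\ \ell_n<\eta<2\ell_n\},\qquad B_n:=T_n\cap\{|\xi-\xi_n|<R_n/4\}.
\]
The strips $T_n$ are pairwise disjoint and lie in $\{r<1/2\}$. On $B_n$, derivatives and Sobolev norms are taken with respect to $\zeta$. There $\rho$, $\rho^{-1}$, and their derivatives are $\pe1$, and $\max\rho\le C\min\rho$.

\medskip
\noindent{\it Step 2.} Let $\Phi_K$ be the flow of $X$ at time $K$; it preserves the area. In $\Sigma$ we have $X\cdot\nabla_x=\rho^{-1}\partial_\xi$. Hence $\Phi_K$ is the translation $(\tau,\eta)\mapsto(\tau+K,\eta)$ in the coordinate
\[
\tau(\xi,\eta):=\int_0^\xi\rho(s,\eta)\,\de s.
\]
We put $\tau_0(\xi):=\tau(\xi,0)=c\,\sign(\xi)|\xi|^{1-a}$ and
\[
K_n:=\tau_0(\xi_{n-1})-\tau_0(\xi_n)\quad(n\ge1),\qquad K_*:=\sum_{n\ge1}|K_n|\le C'R_0^{1-a}.
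\]
Thus $K_*\to0$ as $\ell_0\to0$. For $|K|\le K_*$, the map $\Phi_K$ sends $T_n\cap\{|\xi|<2R_0\}$ into $T_n$. On these sets the first and second derivatives of $\Phi_K$ and of its inverse are bounded by $C'\ell_n^{-C}$, in either of the variables $x$ and $\zeta$, as one sees from the formula for $\tau$.

The next lemma measures the shear produced by one passage.

\begin{lemma}\label{lem-shear}
Let $n\ge1$ and write $\Phi_{K_n}(\xi,\eta)=(\Xi(\xi,\eta),\eta)$. Set $\Theta:=\Xi/\ell_{n-1}$ and $\Lambda:=\ell^{-1-a}$. Then the following hold on $B_n$:
\begin{itemize}
\item[(i)] $|\Xi-\xi_{n-1}|<R_{n-1}/16$;
\item[(ii)] $\partial_\eta\Theta$ has constant sign, $|\partial_\eta\Theta|\asymp\Lambda$, and $\max|\partial_\eta\Theta|\le C\min|\partial_\eta\Theta|$;
\item[(iii)] $|\partial_\xi\Theta|\pe\ell^{-1}$, and $|\nabla^j\Theta|\pe\Lambda\ell^{1-j}$ for $j\ge1$.
\end{itemize}
\end{lemma}

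\begin{proof}
The function $\Xi$ is determined by
\begin{equation}\label{Xi}
\tau(\Xi,\eta)=\tau(\xi,\eta)+K_n.
\end{equation}
The integral of $|s|^{-a}-(s^2+\eta^2)^{-a/2}$ over $\R$ equals $C\eta^{1-a}$, so $|\tau-\tau_0|\le C\eta^{1-a}$. Therefore $|\tau_0(\Xi)-\tau_0(\xi_{n-1})|\le CR_n^{1-a}$. This gives (i), because $R_n/R_{n-1}=\ell_{n-1}^{\delta^2}$ is small.

Differentiating \eqref{Xi}, we find
\[
\rho(\Xi,\eta)\,\partial_\xi\Xi=\rho(\xi,\eta),\qquad
\rho(\Xi,\eta)\,\partial_\eta\Xi=\frac a{\nu^2}\int_\xi^\Xi\frac{\eta\,\de s}{(s^2+\eta^2)^{1+a/2}}.
\]
The interval of integration contains $[-2\ell,2\ell]$. Thus the integral has the sign of $K_n$, and its modulus lies between $c\ell^{-a}$ and $C\ell^{-a}$. By (i), $\rho(\Xi,\eta)$ lies between $cR_{n-1}^{-a}$ and $CR_{n-1}^{-a}$. This proves (ii) and the first bound in (iii).

At the points $(\xi,\eta)$ and $(\Xi,\eta)$, every derivative of $\tau$ involving $\partial_\xi$ is a derivative of $\rho$, hence is $\pe1$. Moreover $|\partial_\eta^j\tau|\le C\ell^{1-a-j}$ for $j\ge1$, since $|\partial_\eta^j\rho|\le C|\zeta|^{-a-j}$. Differentiating \eqref{Xi} repeatedly and using $a<1$, we obtain by induction $|\nabla^j\Xi|\pe\ell^{1-a-j}$, which completes (iii).
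\end{proof}

\subsection{The Green function}
Let $\vartheta_n:=1$ if the side of $\Sigma$ containing the point $\zeta=\xi_n$ lies on $\partial\Omega$, and $\vartheta_n:=0$ otherwise. The second case occurs when $N\ge2$ and $n$ is odd. Let $D_n$ be the disc $\{|\zeta-\xi_n|<R_n/2\}$ if $\vartheta_n=0$, and its upper half if $\vartheta_n=1$. In both cases the coordinate $\zeta$ identifies $D_n$ with a subset of $\Omega$.

The size of a perturbation $h$, supported in the strips, will be measured by
\[
\lambda_n(h):=\int_\Sigma h\,\mu_n(\eta)\,e^{-\ii\xi/\ell_n}\,\de x,\qquad
\mu_n(\eta):=e^{\eta/\ell_n}-\vartheta_ne^{-\eta/\ell_n}.
\]
Note that
\begin{equation}\label{mu}
R_n\le\mu_n\le3\quad\text{on }T_{n+1}.
\end{equation}
We also fix a cut-off function $\chi_1(\xi)$ with values in $[0,1]$, equal to $1$ for $|\xi-\xi_n|\le R_n/8$, vanishing for $|\xi-\xi_n|\ge R_n/5$, and with derivatives $\pe1$.

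\begin{lemma}\label{lem-green}
Let $n\ge1$ and $B:=B_n$.
\begin{itemize}
\item[(i)] If $h\in L^1(\Omega)$ vanishes on $D_n\cap\{\eta>\ell/2\}$, then for $j\ge1$
\[
\|\nabla^jGh\|_{L^\infty(B)}\pe\ell^{-j}\|h\|_1,\qquad \|\nabla^jGh\|_{L^1(B)}\pe\ell^{2-j}\|h\|_1.
\]
\item[(ii)] Let $p\in(1,\infty)$ depend only on $\delta$, let $E\in C_c^\infty(B;\R^2)$, and set $g:=\int_BG(\cdot,\zeta')\dive E(\zeta')\,\de\zeta'$. Then $\|\nabla g\|_{L^p(B)}\pe\|E\|_{L^p(B)}$.
\item[(iii)] If $h$ is compactly supported in $B$, then $\|\nabla Gh\|_{H^j(B)}\pe\|h\|_{H^{j-1}(B)}$ for $j\ge1$.
\item[(iv)] Let $h_1$ be supported in $T_{n+1}\cap\{|\xi-\xi_n|<R_n/16\}$, and let $h_3$ vanish on $D_n$. Then for $\ell<\eta<2\ell$
\[
\Big|\int\chi_1e^{-\ii\xi/\ell}\,\partial_\xi G(h_1+h_3)\,\de\xi-\frac\ii2e^{-\eta/\ell}\lambda_n(h_1)\Big|\pe\ell\,(\|h_1\|_1+\|h_3\|_1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $\zeta\in D_n$ and $x'\in\Omega$ we write $G(\zeta,x')=G_0(\zeta,x')+H(\zeta,x')$. Here $G_0:=0$ if $x'\notin D_n$, while
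\[
G_0:=-\frac1{2\pi}\log|\zeta-\zeta'|+\frac{\vartheta_n}{2\pi}\log|\zeta-\overline{\zeta'}|
\]
if $x'$ corresponds to $\zeta'\in D_n$. By conformal invariance $H(\cdot,x')$ is harmonic in $D_n$, and it vanishes on the real axis when $\vartheta_n=1$. Its $L^1(D_n)$ norm is $\pe1$, uniformly in $x'$. Interior estimates, after an odd reflection if $\vartheta_n=1$, give
\begin{equation}\label{H}
|\nabla_\zeta^jH(\zeta,x')|\pe1\qquad\text{for }\zeta\in B,\ x'\in\Omega.
\end{equation}
Since $H$ is symmetric on $D_n\times D_n$, the same argument in the second variable bounds its mixed derivatives on $B\times B$.

In (i) we have $|\nabla^jG_0|\le C|\zeta-\zeta'|^{-j}$ with $|\zeta-\zeta'|\ge\ell/2$. It suffices to integrate over a strip of width $\ell$ and to use \eqref{H}; the logarithm which appears for $j=1$ is $\pe1$. Statements (ii) and (iii) follow from the Calder\'on--Zygmund estimates for the two logarithmic kernels and from the bounds on $H$.

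As for (iv), the Fourier transform of the conjugate Poisson kernel gives, for $0<\eta'<\eta$,
\[
\int_\R e^{-\ii\xi/\ell}\,\partial_\xi G_0\,\de\xi=\frac\ii2\,e^{-\eta/\ell}\mu_n(\eta')\,e^{-\ii\xi'/\ell}.
\]
If $|\xi'-\xi_n|<R_n/16$, one integration by parts shows that inserting $\chi_1$ changes this integral by at most $C\ell/R_n$. By \eqref{H}, another integration by parts shows that the contribution of $H$ is $\pe\ell$ for every $x'\in\Omega$. We conclude by integrating against $h_1+h_3$.
\end{proof}

\section{Proof of the amplification result}\label{sec-amp}

In this section we describe one stage of the cascade. Its input is a perturbation of the following kind, where $c_*\in(0,1/2]$ depends only on $\alpha$ and $\nu$ and is fixed at the end of the section.

\begin{definition}\label{def-ready}
A function $h=h_1+h_2+h_3\in L^1(\Omega)$ is \emph{ready for stage $n$} if
\begin{itemize}
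\item[(a)] $h_1$ is supported in $T_{n+1}\cap\{|\xi-\xi_n|<R_n/16\}$, and
\[
\|h_1\|_1\le2M_{n+1},\qquad|\lambda_n(h_1)|\ge c_*R_nM_{n+1};
\]
\item[(b)] $h_2$ is supported in $\bigcup_{i\ge n+2}T_i$, and $\|h_2\|_1\le4M_{n+2}$;
\item[(c)] $h_3$ is supported in $\{r\ge1\}$, and $\|h_3\|_1\le M_{n+1}$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop-amp}
Let $n\ge1$ and let $h$ be ready for stage $n$. There exists $\psi_n\in C_c^\infty(B_n)$, with
\begin{equation}\label{pattern-bound}
|\nabla^j\psi_n|\pe\ell^{a-\eps}\Lambda^{j-2}\qquad(j\ge0),
\end{equation}
which has the following property. Set $u_n:=\nabla_x^\perp\psi_n$ and $\omega_n:=-\Delta_x\psi_n$. The problem
\begin{equation}\label{lin}
\partial_ts+u_n\cdot\nabla_xs+\nabla_x^\perp G(h+s)\cdot\nabla_x\omega_n=0,\qquad s(0)=0,
\end{equation}
has a smooth solution on $[0,1]$, compactly supported in $B_n$, and
\begin{gather}
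\|s(t)\|_{C^2}+\|\partial_ts(t)\|_{C^1}\le C'\ell^{-C}M_n\qquad\forall t\in[0,1],\label{s-reg}\\
\|s(1)\|_1\le2M_n,\qquad\big|\lambda_{n-1}\big(s(1)\circ\Phi_{-K_n}\big)\big|\ge c_*R_{n-1}M_n.\label{s-out}
\end{gather}
\end{proposition}

\begin{proof}
We write $B:=B_n$, $M':=M_{n+1}$, $\varphi:=Gh$, and $v:=\partial_\xi\varphi$. By Lemma \ref{lem-green}(i),
\begin{equation}\label{phi}
\|\nabla^j\varphi\|_{L^\infty(B)}\pe\ell^{-j}M',\qquad\|\nabla^j\varphi\|_{L^1(B)}\pe\ell^{2-j}M'\qquad(j\ge1).
\end{equation}

\medskip
\noindent{\it Step 1: the incoming velocity.} Let $\chi_2$ be a cut-off function with values in $[0,1]$, supported in $[5/4,7/4]$ and equal to $1$ on $[4/3,5/3]$. Set
\[
\chi:=\chi_1(\xi)\chi_2(\eta/\ell),\qquad I:=\int_B\chi|v|\,\de\zeta.
\]
We bound $I$ from below by inserting the factor $e^{-\ii\xi/\ell}$ in the integral with respect to $\xi$. We apply Lemma \ref{lem-green}(iv) to $h_1+h_3$ and Lemma \ref{lem-green}(i) to $h_2$. Since $M_{n+2}\le\ell^\eps M'$, we obtain
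\[
I\ge c\,c_*\,\ell R_nM'-C'\ell^{-C\delta}(\ell^2+\ell^{1+\eps})M'.
\]
The last term is negligible. Together with \eqref{phi}, this gives
\begin{equation}\label{I}
I\asymp\ell M'.
\end{equation}

\medskip
\noindent{\it Step 2: choice of the ripple.} Let $A$ be the product of $\chi$ and of the mollification of $\sign v$ at scale $\varrho:=\ell^{1+C_1\delta}$. Then $|A|\le\chi$. The inequality $|v(\zeta)|-v(\zeta)\sign v(\zeta')\le2|v(\zeta)-v(\zeta')|$ yields
\[
\int_B(\chi|v|-Av)\,\de\zeta\le2\varrho\,\|\nabla v\|_{L^1(B)}\pe\varrho M'.
\]
By \eqref{I} we can fix $C_1$, depending only on $\alpha$ and $\nu$, so that
\begin{equation}\label{A}
0\le\chi|v|-Av,\qquad\int_B(\chi|v|-Av)\,\de\zeta\le\ell^{2\delta}I,\qquad|\nabla^jA|\pe\ell^{-j}.
\end{equation}

With $\Theta$ as in Lemma \ref{lem-shear}, set
\[
q:=\Lambda^{-2}\rho^{-1}(\partial_\eta\Theta)^3,\qquad q_0:=\sup_B|q|.
\]
The function $q$ has constant sign, $|q|\ge cq_0$ on $B$, and $q_0\asymp\Lambda$. We define
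\begin{equation}\label{pattern}
b:=\frac{M_n}{q_0I},\qquad\psi_n:=b\,\Lambda^{-2}A\cos\Theta.
\end{equation}
By \eqref{scales} and \eqref{I},
\begin{equation}\label{b}
b\asymp\ell^{a-\eps}\le\ell^\eps,\qquad b\Lambda\ell M'\asymp M_n,\qquad bM'\asymp\ell^aM_n.
\end{equation}
Lemma \ref{lem-shear}(iii) and \eqref{A} give \eqref{pattern-bound}. Consequently $\omega_n=-\rho^{-1}\Delta_\zeta\psi_n$ and the field $V:=\rho^{-1}\nabla_\zeta^\perp\psi_n$, which represents $u_n$ in the variable $\zeta$, satisfy
\begin{equation}\label{V}
|\nabla^j\omega_n|\pe b\Lambda^j,\qquad|\nabla^jV|\pe b\Lambda^{j-1}.
\end{equation}

In the third derivatives of $A\cos\Theta$, all terms are $\pe\Lambda^2/\ell$, except for the term $A(\partial_\eta\Theta)^3\sin\Theta$ in $\partial_\eta^3(A\cos\Theta)$. Hence
\[
|\partial_\eta\omega_n+b\,qA\sin\Theta|+|\partial_\xi\omega_n|\pe b/\ell.
\]
Using \eqref{phi} and \eqref{b}, we infer that
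\begin{equation}\label{source}
\big\|[\varphi,\omega_n]-b\,qAv\sin\Theta\big\|_{L^1(B)}\pe bM'\pe\ell^aM_n.
\end{equation}

\medskip
\noindent{\it Step 3: the self-interaction of $s$ is negligible.} Let $Y_t$ be the flow of $V$. It preserves the measure $\rho\,\de\zeta$ and the support of $\chi$. By \eqref{V}, for $|t|\le1$ we have $|\nabla Y_t|\le2$ and $|\nabla^jY_t|\le C'\ell^{-C}$. Setting $\varphi_s:=Gs$, problem \eqref{lin} is equivalent to
\begin{equation}\label{duhamel}
s(t)=-\int_0^t\big(\rho^{-1}[\varphi+\varphi_s(t'),\omega_n]\big)\circ Y_{t'-t}\,\de t'.
\end{equation}
This is a linear Volterra equation, whose operator is bounded in every $H^j$ on functions supported in the support of $\chi$. Picard iteration gives a unique smooth solution.

Let $p\in\{1+\delta,2\}$, let $p'$ be the conjugate exponent, and let $E$ and $g$ be as in Lemma \ref{lem-green}(ii). By the symmetry of $G$, by \eqref{duhamel}, and by an integration by parts,
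\begin{align*}
\int_B\nabla\varphi_s(t)\cdot E\,\de\zeta&=-\int_Bs(t)\,g\,\rho\,\de\zeta\\
&=-\int_0^t\!\!\int_B\omega_n\,[\varphi+\varphi_s(t'),g\circ Y_{t-t'}]\,\de\zeta\,\de t'.
\end{align*}
No derivative falls on $\omega_n$ in the last integral. Since $|\omega_n|\pe b$ and $\|\nabla g\|_{L^{p'}(B)}\pe\|E\|_{L^{p'}(B)}$, we get
\[
\sup_t\|\nabla\varphi_s(t)\|_{L^p(B)}\pe b\Big(\|\nabla\varphi\|_{L^p(B)}+\sup_t\|\nabla\varphi_s(t)\|_{L^p(B)}\Big).
\]
By \eqref{b} the last term can be absorbed, so that
\begin{equation}\label{feedback}
\sup_t\|\nabla\varphi_s(t)\|_{L^p(B)}\pe b\,\|\nabla\varphi\|_{L^p(B)}.
\end{equation}

We first take $p=2$. Formula \eqref{duhamel} gives
\[
\sup_t\|s(t)\|_{H^j(B)}\le C'\ell^{-C}\Big(\|\nabla\varphi\|_{H^j(B)}+\sup_t\|\nabla\varphi_s(t)\|_{H^j(B)}\Big).
\]
For $j=0$ the right-hand side is controlled by \eqref{phi} and \eqref{feedback}. For $j\ge1$ it is controlled by \eqref{phi}, Lemma \ref{lem-green}(iii), and the case $j-1$. Thus $\|s(t)\|_{H^5(B)}\le C'\ell^{-C}M'$. The equation and the Sobolev embedding give \eqref{s-reg}, in either of the variables $x$ and $\zeta$.

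We then take $p=1+\delta$. Interpolating in \eqref{phi}, we have $\|\nabla\varphi\|_{L^p(B)}\pe\ell M'$. Since $|B|\le1$, it follows from \eqref{feedback} that $\|\nabla\varphi_s(t)\|_{L^1(B)}\pe b\ell M'$. Therefore
\begin{equation}\label{err1}
\|[\varphi_s(t),\omega_n]\|_{L^1(B)}\pe b^2\Lambda\ell M'\pe bM_n.
\end{equation}
Finally, let $z:=\rho^{-1}[\varphi,\omega_n]$. By \eqref{phi} and \eqref{V}, for $|t|\le1$,
\begin{equation}\label{err2}
\|z\circ Y_t-z\|_1\le\|V\cdot\nabla z\|_1\pe\frac b\Lambda\big(b\Lambda^2\ell M'+b\Lambda M'\big)\pe bM_n.
\end{equation}
Inserting \eqref{source}, \eqref{err1}, and \eqref{err2} in \eqref{duhamel}, we conclude that
\begin{equation}\label{s1}
\big\|\rho\,s(1)+b\,qAv\sin\Theta\big\|_{L^1(B)}\pe\ell^\eps M_n.
\end{equation}

\medskip
\noindent{\it Step 4: the outgoing perturbation.} We have $b\int_B|qAv|\,\de\zeta\le bq_0I=M_n$. Hence \eqref{s1} gives the first inequality in \eqref{s-out}.

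Write $\mu:=\mu_{n-1}$. Since $\Phi_{K_n}$ preserves the area and the coordinate $\eta$, the definition of $\Theta$ gives
\[
\lambda_{n-1}\big(s(1)\circ\Phi_{-K_n}\big)=\int_B\rho\,s(1)\,\mu\,e^{-\ii\Theta}\,\de\zeta.
\]
By \eqref{s1} and \eqref{mu}, the imaginary part of this number is, up to an error $\pe\ell^\eps M_n$,
\[
b\int_Bq\mu Av\sin^2\Theta\,\de\zeta=\frac b2\int_Bq\mu Av\,\de\zeta-\frac b2\int_Bq\mu Av\cos2\Theta\,\de\zeta.
\]
In the last term we integrate by parts in $\eta$. By Lemma \ref{lem-shear}, \eqref{phi}, and \eqref{A}, its modulus is at most
\[
b\int_B\Big|\partial_\eta\Big(\frac{q\mu Av}{\partial_\eta\Theta}\Big)\Big|\,\de\zeta\pe bM'\pe\ell^aM_n.
\]
For the other term we use the constant sign of $q$, together with \eqref{mu} and \eqref{A}:
\[
\frac b2\Big|\int_Bq\mu Av\,\de\zeta\Big|\ge\frac b2\,q_0I\,(cR_{n-1}-3\ell^{2\delta})=\frac12(cR_{n-1}-3\ell^{2\delta})M_n.
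\]
Here $c$ is the constant in $|q|\ge cq_0$, which does not depend on $c_*$. Since $R_{n-1}\ge\ell^\delta$, the second inequality in \eqref{s-out} holds with $c_*:=\min\{c/4,1/2\}$.
\end{proof}

\begin{remark}
The ripple depends on the input through $A$ and $b$. Because of this choice, the constants in \eqref{s-out} are the same as in Definition \ref{def-ready}(a). Thus the errors of one stage do not accumulate in the following ones.
\end{remark}

\section{The non-uniqueness result}\label{sec-main}

We begin with the identity which reduces the problem to a linear one.

\begin{remark}[Golovkin's argument \cite{Go}]\label{golovkin}
Let $\bar u:=\nabla^\perp G\bar\omega$ and $w:=\nabla^\perp G\sigma$, and suppose that
\begin{equation}\label{linearized}
\partial_t\sigma+\bar u\cdot\nabla\sigma+w\cdot\nabla\bar\omega=0.
\end{equation}
Then both functions $\omega^\pm:=\bar\omega\pm\sigma$ satisfy $\partial_t\omega^\pm+(\bar u\pm w)\cdot\nabla\omega^\pm=F$, with the same right-hand side
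\begin{equation}\label{F}
F:=\partial_t\bar\omega+\bar u\cdot\nabla\bar\omega+w\cdot\nabla\sigma.
\end{equation}
\end{remark}

\begin{theorem}\label{main}
Under the standing assumptions, there exist $F,\omega^+,\omega^-\in C^\gamma([0,1]\times\R^2)$, vanishing for $t=0$ and outside $\Omega$, such that $\omega^+$ and $\omega^-$ are both solutions with source $F$ and
\[
\omega^+(2^{-n})\ne\omega^-(2^{-n})\qquad\forall n\ge0.
\]
The velocities $\nabla^\perp G\omega^\pm$ solve \eqref{euler} with the same force $f\in L^\infty(0,1;C^{1,\gamma}(\R^2))$.
\end{theorem}

\begin{proof}
In this proof derivatives are taken with respect to $t$ and $x$, and functions are extended by zero outside $\Omega$.

Let $J_n:=[2^{-n},2^{1-n}]$. Let $\beta_n$ and $\tilde\beta_n$ be rescaled copies of a fixed non-negative smooth function, with integral $1$, supported inside the first and the second half of $J_n$, respectively. We set
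\[
k:=\sum_{n\ge1}K_n\tilde\beta_n.
\]
Since $K_n$ decays faster than any exponential, $k\in C^\infty([0,1])$ and all its derivatives vanish at $t=0$. Moreover $\int_0^1|k|\,\de t=K_*$.

\medskip
\noindent{\it Step 1: finite cascades.} Fix $m\ge1$. We construct a solution of \eqref{linearized} on $[2^{-m},1]$, of the form
\[
\bar\omega=k\,\omega_S+\sum_{n=1}^m\beta_n\omega_n,\qquad\sigma=\sigma^F+\sum_{i=1}^{m+1}\sigma_i.
\]
Each $\sigma_i(t)$ will be supported in $T_i$, and $\sigma^F(t)$ in $\{3/2\le r\le3\}$. We arrange that $\sigma(2^{-n})$ is ready for stage $n$ for $n=m,\dots,0$, with
\[
h_1=\sigma_{n+1},\qquad h_2=\sum_{i\ge n+2}\sigma_i,\qquad h_3=\sigma^F.
\]
For $i\le m$, the function $\sigma_i$ will vanish before the time $2^{-i}$.

At time $2^{-m}$ the only nonzero term is $\sigma_{m+1}$. We take it to be a rescaled non-negative bump with integral $M_{m+1}$, supported in the disc of radius $\ell_{m+1}/4$ centered at $\zeta=\xi_m+\frac32\ii\ell_{m+1}$. The factor $e^{-\ii\xi/\ell_m}$ is almost constant on this disc. By \eqref{mu}, $\sigma(2^{-m})$ is ready for stage $m$.

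Suppose that $h:=\sigma(2^{-n})$ is ready for stage $n\ge1$, and let $\psi_n$ and $s$ be given by Proposition \ref{prop-amp}. On the first half of $J_n$ we have $\bar\omega=\beta_n\omega_n$ and $\bar u=\beta_nu_n$. We keep all the previous terms of $\sigma$ constant, and we set
\[
\sigma_n(t):=s\Big(\int_{2^{-n}}^t\beta_n\,\de t'\Big).
\]
Since $h$ vanishes on $B_n$, we have $u_n\cdot\nabla h=0$, and \eqref{linearized} follows from \eqref{lin}.

On the second half of $J_n$ we have $\bar\omega=k\omega_S$ and $\bar u=kX$. We let each $\sigma_i$, $i\ge n$, be transported by $kX$. It stays in $T_i$ and keeps its $L^1$ norm, which is at most $2M_i$. We let $\sigma^F$ solve
\begin{equation}\label{far}
\partial_t\sigma^F+kX\cdot\nabla\sigma^F=-k\,\nabla^\perp G\sigma\cdot\nabla\omega_S.
\end{equation}
Then \eqref{linearized} holds again.

To solve \eqref{far}, consider the rectangles
\[
Q:=\{1\le r\le4,\ 0\le\theta\le\alpha\},\qquad Q':=Q\cap\{3/2\le r\le7/2\}
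\]
in the variables $(r,\theta)$. On $Q$ the field $X$ is smooth and tangent to the two sides of the corner. The source in \eqref{far} is supported in $\{2\le r\le3\}$, the field $X$ vanishes for $r\ge3$, and $K_*$ is small. Hence $\sigma^F$ stays supported in $\{3/2\le r\le3\}$. The $\sigma_i$ vanish on $Q$, so the Schauder estimates up to a flat boundary give
\begin{equation}\label{schauder}
\|G\sigma\|_{C^{3,1/2}(Q')}\le C'\big(\|\sigma^F\|_{C^{1,1/2}(Q)}+\|\sigma\|_1\big).
\end{equation}
Thus \eqref{far} is solved by Picard iteration along the flow of $kX$. Gronwall's lemma on $[2^{-m},2^{1-n}]$ yields
\begin{equation}\label{far-bound}
\|\sigma^F(t)\|_{C^{2,1/2}(Q)}\le C'K_*M_n\qquad\forall t\in J_n.
\end{equation}
In particular $\|\sigma^F(t)\|_1\le M_n$ if $\ell_0$ is small. The source in \eqref{far} vanishes on the two sides of the corner, because $G\sigma$ and $\omega_S$ do. Hence $\sigma^F$ vanishes there as well.

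At the end of $J_n$ we have $\sigma_n=s(1)\circ\Phi_{-K_n}$. By Lemma \ref{lem-shear}(i) and \eqref{s-out}, this function satisfies condition (a) of Definition \ref{def-ready} for stage $n-1$. Condition (b) holds because $\sum_{i\ge n+1}2M_i\le4M_{n+1}$, and (c) has just been checked. This completes the induction.

\medskip
\noindent{\it Step 2: estimates independent of $m$.} Once created, $\sigma_i$ is only composed with maps $\Phi_K$ such that $|K|\le K_*$. By \eqref{s-reg} and the bounds on $\Phi_K$, the functions $\sigma_i$ and $\nabla\sigma_i$ are Lipschitz in $(t,x)$, with norm at most
\[
C'\ell_i^{-C}M_i=C'\ell_i^{\eps/\delta-C}.
\]
The same is true for the initial bump $\sigma_{m+1}$. Since $C$ does not depend on $\delta$, the exponent is as large as we wish. By \eqref{far}--\eqref{far-bound}, $\sigma^F$ and $\nabla\sigma^F$ are Lipschitz on $[2^{-m},1]\times Q$, uniformly in $m$. It follows that $\sigma$ is uniformly Lipschitz in $(t,x)$.

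The strip $T_i$ has distance at least $c\ell_i$ from $\partial\Omega$. Interior estimates for $G\sigma$ and $G\partial_t\sigma$ bound $w$, $\nabla w$, and $\partial_tw$ on $T_i$ by $C'\ell_i^{-C}$. Hence $w\cdot\nabla\sigma_i$ has Lipschitz norm at most $C'\ell_i^{\eps/\delta-C}\le C'\ell_i$. Similarly, boundary estimates on $Q'$ show that $w\cdot\nabla\sigma^F$ is uniformly Lipschitz; it vanishes on the sides of the corner. Therefore $\sigma$ and $w\cdot\nabla\sigma$ are uniformly Lipschitz on $[2^{-m},1]\times\R^2$, and their moduli on $J_n$ are at most $C'\ell_n$.

The functions $k$ and $\beta_n$ have disjoint supports, so \eqref{F} reads
\[
F=\dot k\,\omega_S+k^2X\cdot\nabla\omega_S+\sum_{n=1}^m\big(\dot\beta_n\omega_n+\beta_n^2\,u_n\cdot\nabla\omega_n\big)+w\cdot\nabla\sigma.
\]
The first two terms, and also $k\omega_S$, do not depend on $m$, are Lipschitz on $[0,1]\times\R^2$, and vanish at $t=0$. Recall that $2^n\pe1$. By \eqref{pattern-bound}, the $n$-th term of the sum and the function $\beta_n\omega_n$ have supremum $\pe\ell_n^{a-\eps}$ and Lipschitz constant $\pe\ell_n^{a-\eps}\ell_n^{-1-a}$. Their $C^\gamma$ norms are therefore
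\[
\pe\ell_n^{\,a-\eps-\gamma(1+a)},
\]
and they are summable by \eqref{eps}, provided that $\delta$ is small.

We conclude that $\bar\omega$, $\sigma$, and $F$ are bounded in $C^\gamma([2^{-m},1]\times\R^2)$, and that their suprema on $J_n\times\R^2$ tend to zero as $n\to\infty$. Both statements are uniform in $m$.

\medskip
\noindent{\it Step 3: the limit $m\to\infty$.} By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence of $(\bar\omega,\sigma,F)$ converges uniformly on $[t_0,1]\times\R^2$ for every $t_0>0$. The limits, denoted in the same way, extend to functions in $C^\gamma([0,1]\times\R^2)$ which vanish at $t=0$ and outside $\Omega$.

The velocities converge in $L^2(\Omega)$, locally uniformly in time. By Remark \ref{golovkin}, the functions $\omega^\pm:=\bar\omega\pm\sigma$ satisfy the vorticity equation with source $F$ in the sense of distributions on $(0,1)\times\Omega$. They are continuous and vanish at $t=0$, so they are solutions in the sense of Definition \ref{def-sol}.

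For every $m\ge n$, Definition \ref{def-ready}(a) and \eqref{mu} give
\[
\|\sigma(2^{-n})\|_1\ge\tfrac13c_*R_nM_{n+1}.
\]
This bound passes to the limit, and shows that $\omega^+(2^{-n})\ne\omega^-(2^{-n})$.

Finally, set $f(t):=-\frac1{2\pi}\nabla^\perp\big(\log|\cdot|*F(t)\big)$. Then $\curl f=F$, and $f$ is bounded in $C^{1,\gamma}(\R^2)$ by the Schauder estimates.
\end{proof}

We now characterize the polygons in which uniqueness holds.

\begin{corollary}\label{polygons}
Let $\Omega$ be the interior of a simple polygon. The following are equivalent:
\begin{itemize}
\item[(i)] for every bounded $F$ there is at most one solution with source $F$;
\item[(ii)] $\Omega$ is a rectangle or a triangle with no obtuse angle.
\end{itemize}
\end{corollary}

\begin{proof}
The interior angles of a polygon with $d$ vertices add up to $(d-2)\pi$. Hence (ii) holds if and only if no angle exceeds $\pi/2$. If some angle does, (i) fails by Theorem \ref{main}.

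If none does, Di Plinio and Temam \cite{DT} prove that $\|Gh\|_{W^{2,p}(\Omega)}\le C_\Omega\,p\,\|h\|_{L^\infty(\Omega)}$ for all $2\le p<\infty$. Yudovich's argument then applies. The difference $w$ of two velocities is bounded, vanishes at $t=0$, and satisfies
\[
\frac{\de}{\de t}\|w\|_{L^2}^2\le C_0\,p\,\|w\|_{L^2}^{2-2/p}
\]
with $C_0$ independent of $p$. Hence $\|w(t)\|_{L^2}^2\le(C_0t)^p$. Letting $p\to\infty$ and iterating in time, we obtain $w=0$.
\end{proof}

\begin{remark}
The energy balance does not select between the two solutions. For any solution, $\partial_t\omega=F-\dive(u\omega)$ is bounded in $H^{-1}(\Omega)$. Testing with $G\omega$ and using $u\cdot\nabla G\omega=0$, we find
\[
\frac12\|u(t)\|_{L^2(\Omega)}^2=\int_0^t\!\!\int_\Omega f\cdot u\,\de x\,\de t'.
\]
\end{remark}

\begin{remark}
The force has three roles in the proof. It reverses the flow at the corner, it creates and removes the ripples, and it absorbs the quadratic term $w\cdot\nabla\sigma$. Our argument gives no information on the unforced equations, nor on forces of class $C^\infty$.
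\end{remark}

\end{document}
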